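\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}

\swapnumbers

\theoremstyle{plain}
\newtheorem{blank}{}[section]
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\newtheorem*{thmc}{Theorem~C}
\newtheorem*{cor}{Corollary}

\DeclareMathOperator{\Cl}{cl}
\DeclareMathOperator{\Bd}{bd}
\DeclareMathOperator{\Fr}{fr}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dis}{d}
\newcommand{\dH}{\dis_{\mathrm H}}
\newcommand{\alg}{^{\mathrm{alg}}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\set}[1]{\{\, #1\,\}}
\newcommand{\inv}{^{-1}}
\newcommand{\e}{\epsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\rbar}{\overline\R}
\newcommand{\rr}{\mathfrak R}

\makeatletter
\def\th@plain{\slshape}
\makeatother

\begin{document}

\title[Counting rational points versus defining the integers]
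{Expansions of the real field:\\ counting rational points versus defining the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed subset of $\mathbb R^n$ either satisfies the
conclusion of the Pila--Wilkie counting theorem or defines $\mathbb N$
over $(\mathbb R,+,\cdot\,)$. The counting theorem holds for all sets
definable in an expansion of $(\mathbb R,+,\cdot\,)$ if and only if every
definable subset of $\mathbb R$ has interior or is nowhere dense. In
particular, it holds in all d-minimal expansions, and in some expansions
that interpret second-order arithmetic. The underlying geometric result is
that, if $\mathbb N$ is not definable, then every compact definable set is
within Hausdorff distance $\delta$ of a union of $O(\delta^{-\epsilon})$
semialgebraic sets of bounded complexity and no larger dimension. The
bounds are uniform in definable families.
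\end{abstract}

\maketitle

We take for granted the elements of definability theory over the real field
$\rbar:=(\R,+,\cdot\,)$, including cell decomposition; see van den
Dries~\cite{ominbook}. Throughout, $\rr$ is an expansion of $\rbar$, and
``definable'' means ``definable in $\rr$ with parameters''. We call $\rr$
\textbf{noiseless} if each definable subset of $\R$ has interior or is
nowhere dense, a condition introduced by Miller~\cite{tameness}. A noiseless
structure does not define $\Q$, and so does not define~$\N$.

How much of o-minimal geometry remains if we know only that $\rr$ does not
define~$\N$? Friedman, Kurdyka, Miller and Speissegger~\cite{fkms} showed
that this hypothesis puts no bound on logical complexity. They built a
Cantor set $K$ such that $(\rbar,K)$ defines a Borel isomorph of
$(\rbar,\N)$, while the expansion by $K$ of any exponentially bounded
o-minimal expansion of $\rbar$ is noiseless. Their proof works by keeping
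covering numbers small, and small covering numbers later turned out to be
forced. If $\N$ is not definable, then bounded nowhere dense definable
subsets of $\R$ have Minkowski dimension zero~\cite{fhm}, and topological
and Assouad dimension agree on closed definable sets~\cite{hm}. Moreover,
continuous definable functions are generically $C^r$ for each
$r$~\cite{hw}. These are results about dimension and generic behavior. We
show here that the same hypothesis yields the counting theorem of Pila and
Wilkie~\cite{pw}, on which many of the diophantine applications of
o-minimality rest.

For $X\subseteq\R^n$ and $g,H\geq 1$, let $X(g,H)$ be the set of points of
$X$ all of whose coordinates are algebraic, of degree at most $g$ and of
absolute multiplicative height at most~$H$. Let $X\alg$ be the union of the
infinite connected semialgebraic subsets of~$X$. We say that $X$ has the
\textbf{Pila--Wilkie property} if, for all $g\geq 1$ and $\e>0$,
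$$
\#(X\setminus X\alg)(g,H)=O(H^\e)\quad\text{as }H\to\infty.
$$
By~\cite{pw} and Pila~\cite{pilaalg}, every set definable in an o-minimal
expansion of $\rbar$ has this property. Evidently, $\N$ does not. For closed
sets, there is no other obstruction.

\begin{thma}\leavevmode
\begin{enumerate}
\item[(a)]
Every closed definable set has the Pila--Wilkie property if and only if
$\rr$ does not define $\N$. In this case, every boolean combination of
coordinate projections of closed definable sets has the property.
\item[(b)]
Every definable set has the Pila--Wilkie property if and only if $\rr$ is
noiseless.
\end{enumerate}
\end{thma}

Recall that $\rr$ is \textbf{d-minimal} if each definable subset of $\R$ is
the union of an open set and finitely many discrete sets;
see~\cite{tameness,fh}. Examples are $(\rbar,2^\Z)$ and the expansion of
$\rbar$ by a logarithmic spiral. Such structures are noiseless, so we have

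\begin{cor}
Every set definable in a d-minimal expansion of $\rbar$ has the
Pila--Wilkie property. With $K$ as above, the same is true of every set
definable in $(\rbar,\exp,K)$, although this structure defines sets of
every projective level.
\end{cor}

Counting without o-minimality has been studied in particular settings. Comte
and Miller~\cite{cm} bound the rational points on certain oscillating curves,
and point out the relevance of noiselessness. The d-minimal case is the
subject of J\"ager's thesis~\cite{jaeger}. Eleftheriou~\cite{el} treats
expansions of o-minimal structures by a dense elementary substructure or a
dense independent set. These are not noiseless, and his conclusion is that a
definable set with many algebraic points is \emph{dense} in an infinite
semialgebraic set. Our next result gives this conclusion whenever $\N$ is not
definable, and Theorem~A will follow from it.

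A \textbf{definable family} is a collection $\set{A_t:t\in T}$ of fibers of a
definable $A\subseteq\R^{m+n}$ over a definable $T\subseteq\R^m$. It is a
\textbf{semialgebraic family} if $A$ and $T$ are semialgebraic, so that its
members have bounded complexity. By a \textbf{block of} $X\subseteq\R^n$ we
mean a nonempty connected semialgebraic $C\subseteq\R^n$ such that either
$C\subseteq X$, or both $C\cap X$ and $C\setminus X$ are dense in~$C$.

\begin{thmb}
Suppose that $\rr$ does not define $\N$. Let $\mathcal X$ be a definable
family of subsets of $\R^n$, $g\geq 1$ and $\e>0$. Then there exist $c>0$ and
a semialgebraic family $\mathcal C$ such that, for all $X\in\mathcal X$ and
$H\geq 1$, the set $X(g,H)$ is covered by at most $cH^\e$ members of
$\mathcal C$ that are blocks of $X$.
\end{thmb}

Two things prevent us from simply repeating the o-minimal proof. First, it
begins by covering a bounded definable set with finitely many smooth charts.
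This is hopeless for a Cantor set, and we have no cell decomposition to fall
back on. Second, its induction needs bounds that are uniform in families,
even if only one set is of interest. We have neither definable choice nor
any topological hypothesis on the total space of a family.

We deal with the second difficulty first. From any definable family of finite
sets we extract a single definable discrete set that witnesses the worst
behavior in the family (\ref{extremal}). The theorem of~\cite{fhm} then
becomes uniform (\ref{uniform}). As for the first, points of height at most
$H$ do not notice errors of size $H^{-M}$ when $M$ is large, so it is enough
to \emph{approximate} definable sets by semialgebraic ones. This we do one
variable at a time. Along most lines parallel to an axis, a definable
function is well approximated by a small number of interpolation
polynomials. The values at the interpolation nodes depend definably on the
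remaining variables, and so can themselves be approximated. The outcome is
the following result, in which $\dim X$ is the largest $k$ such that some
coordinate projection of $X$ on $\R^k$ has interior. (For the sets in
question, this is the topological dimension~\cite{hm}.)

\begin{thmc}
Suppose that $\rr$ does not define $\N$. Let $\mathcal X$ be a definable
family of nonempty compact subsets of $[0,1]^n$ of dimension at most $k$, and
let $\e>0$. Then there exist $c>0$ and a semialgebraic family $\mathcal S$ of
compact sets of dimension at most $k$ such that, for all $X\in\mathcal X$ and
$\delta\in(0,1]$, some union of at most $c\delta^{-\e}$ members of
$\mathcal S$ is at Hausdorff distance at most $\delta$ from $X$.
\end{thmc}

Section~\ref{S:prelim} contains the semialgebraic and diophantine lemmas,
followed by the results on uniformity. In Section~\ref{S:main} we prove the
three theorems and deduce an approximate Yomdin--Gromov parametrization. As a
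by-product, we find that an expansion of $\rbar$ with o-minimal open core has
uniform finiteness. Section~\ref{S:conc} concerns sharpness, questions, and
the sources of the methods.

\section{Preliminaries}\label{S:prelim}

Put $I=[0,1]$. We write $\Int$, $\Cl$ and $\Bd$ for interior, closure and
boundary, and put $\Fr(A)=\Cl(A)\setminus A$. The fiber of $A$ over $x$ is
$A_x$. Distance, denoted by $\dis$, refers to the sup norm, so the open ball
$B(x,s)$ is a cube. Put $B(A,s)=\bigcup_{x\in A}B(x,s)$, and let $N(A,s)$ be
the least number of balls of radius $s$ that cover~$A$. Hausdorff distance is
denoted by $\dH$. A set is \textbf{$s$-separated} if its distinct points are
at distance at least~$s$. ``Measure'' means Lebesgue measure, and $\R^0$ is a
point of measure~$1$. A set is \textbf{compatible} with $A$ if it is contained
in or disjoint from~$A$. A function has \textbf{constant sign} if it is
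everywhere positive, everywhere negative, or everywhere zero.

In each proof, some data are fixed (families, and numbers such as $n$, $g$,
$r$, $\e$), while others vary (members of the families, and numbers such as
$\delta$ and $H$). Constants implied by $O(\cdot)$ depend only on the fixed
data. We say that a set \textbf{varies definably} if all of its instances
belong to one definable family that depends only on the fixed data, and
similarly for \textbf{varies semialgebraically}. If all instances are nowhere
dense, then the family can be taken to consist of nowhere dense sets, as this
is a first-order condition on the parameter. By cell decomposition of the
total space, a set that varies semialgebraically has $O(1)$ connected
components and a partition into $O(1)$ cells, all varying semialgebraically.

We quote three theorems.

\begin{blank}[Fornasiero, Hieronymi and Miller~\cite{fhm}]\label{FHM}
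If $\rr$ does not define $\N$ and $A\subseteq\R$ is definable, bounded and
nowhere dense, then $\lim_{\delta\to0^+}\delta^\e N(A,\delta)=0$ for all
$\e>0$. In particular, $A$ has measure zero.
\end{blank}

\begin{blank}[Hieronymi and Walsberg~{\cite[Theorem~B]{hw}}]\label{HW}
If $\rr$ does not define $\N$, $U\subseteq\R^n$ is open, $f\colon U\to\R$ is
definable and continuous, and $r\in\N$, then $f$ is $C^r$ on a dense open
subset of~$U$.
\end{blank}

(This is stated in~\cite{hw} for ``type~A'' structures. As recalled there, an
expansion of $\rbar$ is of type~A exactly when it does not define~$\Z$.)

\begin{blank}[Yomdin~\cite{yomdin}, Gromov~\cite{gromov}; see
also~\cite{bn,pw}]\label{YG}
Let $\mathcal S$ be a semialgebraic family of subsets of a fixed bounded
subset of $\R^n$, all of dimension at most $k$, and let $r\geq1$. Then there
exists $c$ such that each $S\in\mathcal S$ is the union of the images of at
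most $c$ semialgebraic $C^r$ maps $(0,1)^k\to\R^n$ whose partial derivatives
of orders $1,\dots,r$ have norm at most~$1$.
\end{blank}

The next three lemmas involve only semialgebraic sets. The first is standard
(see Basu~\cite{basu}); what matters is that the exponent does not depend on
the family.

\begin{blank}\label{cells}
For every semialgebraic family $\mathcal S$ of subsets of $\R^n$ there exist
$c$ and a semialgebraic family $\mathcal C$ of cells such that, for all
$l\geq1$ and $S_1,\dots,S_l\in\mathcal S$, the space $\R^n$ is covered by at
most $cl^{2^n-1}$ members of $\mathcal C$, each compatible with every $S_i$.
\end{blank}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Put
$$
S_i^*=\set{(x,y)\in\R^{n-1}\times\R: y\in\Bd((S_i)_x)}.
$$
For all $i,j\leq l$, take a decomposition $\mathcal D_{ij}$ of $\R^n$ into
$O(1)$ cells that vary semialgebraically and are compatible with $S_i$,
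$S_i^*$ and $S_j^*$. Inductively, $\R^{n-1}$ is covered by $O(l^{2^n-2})$
cells $D$, varying semialgebraically, that are compatible with the projections
of all these $O(l^2)$ cells. Over such a $D$, each $S_i^*$ is the union of
$O(1)$ graphs of continuous functions. Any two of these $O(l)$ graphs are
equal or disjoint, so they cut $D\times\R$ into $O(l)$ cells, which vary
semialgebraically.

Let $C$ be one of them, and let $i\leq l$. If $C\subseteq S_i^*$, then $C$ lies
in a cell of $\mathcal D_{ii}$. Otherwise, $C$ lies in a component $C'$ of
$(D\times\R)\setminus S_i^*$. Each fiber $C'_x$ is contained in or disjoint
from $(S_i)_x$. Which case holds does not depend on $x\in D$, because $C'$
contains the part over $D$ of a cell of $\mathcal D_{ii}$. Either way, $C$ is
compatible with $S_i$.
\end{proof}

\begin{blank}\label{collapse}
Let $\mathcal S$ be a semialgebraic family of compact subsets of $\R^n$, and
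let $k\leq n$. Then there is a semialgebraic family $\mathcal S'$ of compact
sets of dimension at most $k$ with the following property. If $S\in\mathcal
S$, $s>0$, and no coordinate projection of $S$ on $\R^{k+1}$ contains a ball of
radius $s$, then there exists $S'\in\mathcal S'$ such that $S'\subseteq S$ and
every point of $S$ is within $n^2s$ of $S'$.
\end{blank}

\begin{proof}
Suppose that $m:=\dim S>k$. It is enough to find a compact $S_1\subseteq S$,
varying semialgebraically, such that $\dim S_1<m$ and every point of $S$ is
within $ns$ of $S_1$, for we can then iterate at most $n$ times.

Write $S=S_0\cup\Gamma_1\cup\dots\cup\Gamma_l$, where $l=O(1)$, all pieces vary
semialgebraically, $\dim S_0<m$, and each $\Gamma_i$ is, after a permutation
of coordinates, the graph of a $C^1$ map $h_i$ on an open $D_i\subseteq\R^m$
with first partial derivatives of norm at most~$1$. (Sort the points at which
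$S$ is an $m$-dimensional $C^1$ manifold according to which Pl\"ucker
coordinate of the tangent space is largest in absolute value, and apply $C^1$
cell decomposition with the corresponding $m$ variables listed first. The
bound on derivatives is Cramer's rule.) Let $S_1$ be the closure of
$S_0\cup\bigcup_i\Fr(\Gamma_i)$; then $\dim S_1<m$. Let $x\in D_i$. As $D_i$
contains no ball of radius $s$, a nearest point $x'$ of $\R^m\setminus D_i$
satisfies $\abs{x-x'}<s$. The map $h_i$ is $m$-Lipschitz on the segment
$[x,x')$. Hence, its graph over this segment has an endpoint in
$\Fr(\Gamma_i)$ that is within $ms$ of $(x,h_i(x))$.
\end{proof}

All of the arithmetic that we need is in the following variant of the
Bombieri--Pila lemma~\cite{bp}. It is essential that $M$ is chosen before the
family $\mathcal S$.

\begin{blank}\label{dioph}
Let $n,g\geq1$ and $\e>0$. Then there exist integers $e,M\geq1$ with the
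following property. For every semialgebraic family $\mathcal S$ of nowhere
dense subsets of $\R^n$ there exists $c$ such that, for all $S\in\mathcal S$
and integers $H\geq1$, the set $\bigl(I^n\cap B(S,H^{-M})\bigr)(g,H)$ is
covered by the zero sets of at most $cH^\e$ nonzero real polynomials of degree
at most $e$ in each variable.
\end{blank}

\begin{proof}
We may take $g\in\N$. Put $A=(n+1)g^n+2$, fix an integer $L\geq An/\e$, and put
$$
e=AL^{n-1},\qquad r=Le,\qquad M=Ae.
$$
Then $e^n=Ar^{n-1}$. Each $I^n(g,H)$ is finite, so we may assume that $H$ is
large. By~\ref{YG}, $S\cap[-1,2]^n$ is the union of the images of $O(1)$ maps
$\phi\colon(0,1)^{n-1}\to\R^n$ whose derivatives of orders $1,\dots,r$ have
norm at most $1$. Cover $(0,1)^{n-1}$ by $O(H^\e)$ convex subsets $Q$ of
diameter at most $H^{-A/L}$. It suffices to find, for each $\phi$ and $Q$, one
polynomial that vanishes at every $q\in I^n(g,H)$ within $H^{-M}$ of
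$\phi(Q)$.

Fix $u\in Q$. Consider the polynomials $P$ of degree at most $e$ in each
variable with coefficients in $\{0,1,\dots,H^e\}$. Their number exceeds
$H^{e\cdot e^n}=(H^M)^{r^{n-1}}$. The function $P\circ\phi$ has at most
$r^{n-1}$ partial derivatives of orders $0,\dots,r-1$ at $u$, and each is
$O(H^e)$. Divide the range of each into $H^M$ equal intervals. By the
pigeonhole principle and subtraction, there is a nonzero $P$, with integer
coefficients of absolute value at most $H^e$, for which all of these
derivatives are $O(H^{e-M})$. The derivatives of $P\circ\phi$ of order $r$ are
$O(H^e)$ on $Q$, and $(H^{-A/L})^r=H^{-M}$. By Taylor's theorem,
$P\circ\phi=O(H^{e-M})$ on $Q$. The gradient of $P$ is $O(H^e)$ on $[-1,2]^n$,
so $P(q)=O(H^{e-M})$ for each $q$ as above. On the other hand,
$[\Q(q):\Q]\leq g^n$. If $P(q)\neq0$, then Liouville's
inequality~\cite[Chapter~3]{wald} gives
$$
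\abs{P(q)}\geq\bigl((e+1)^nH^e\cdot H^{ne}\bigr)^{-g^n}
=(e+1)^{-ng^n}H^{2e-M}.
$$
As $H$ is large, we must have $P(q)=0$.
\end{proof}

We turn to uniformity. Given a definable family of finite sets, one would like
to select an extremal member of each cardinality. But cardinality is not
definable, extremal members need not exist, and there may be no way to select.
We get around this by recording only extremal \emph{values}, and by
recognizing them as local minima for the Hausdorff metric. No assumption on
$\rr$ is needed.

\begin{blank}\label{extremal}
Let $\mathcal F$ be a definable family of nonempty finite $1$-separated
subsets of $[1,\infty)$. Then there is a closed and discrete definable
$V\subseteq[1,\infty)$ such that, for every $F\in\mathcal F$, the set
$V\cap[1,\max F]$ has a $1$-separated subset of cardinality $\#F$.
\end{blank}

\begin{proof}
Enlarge $\mathcal F$ so that it contains the nonempty initial segments of its
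members. For $F\in\mathcal F$ and $s>0$, put
$$
\mu_s(F)=\inf\set{\max F':F'\in\mathcal F,\ \dH(F,F')<s}.
$$
Note that $\mu_{1/2}\leq\mu_{1/4}$. Call $F$ \emph{stable} if
$\mu_{1/2}(F)=\mu_{1/4}(F)$, and call this number its \emph{value}. The set
$V$ of values of stable members of $\mathcal F$ is definable.

If $\dH(F,F')<1/4$, then $\mu_{1/2}(F)\leq\mu_{1/4}(F')$ and
$\mu_{1/2}(F')\leq\mu_{1/4}(F)$. Thus, stable sets with different values are
at distance at least $1/4$. A stable set of value at most $R$ is contained in
$[1,R+1]$, and the space of nonempty finite subsets of $[1,R+1]$ is totally
bounded. Hence, $V\cap[1,R]$ is finite for every $R$.

Whenever $\mathcal F$ has a member of cardinality $m$, put
$$
v_m=\inf\set{\max F:F\in\mathcal F,\ \#F=m}.
$$
By deleting maxima, we see that $v_{m-1}\leq v_m-1$ if $m>1$. It therefore
suffices to show that $v_m\in V$. Take $F_0,F_1,\ldots\in\mathcal F$ of
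cardinality $m$ with $\max F_j\to v_m$. By total boundedness, we may pass to a
subsequence in which $\dH(F_0,F_j)<1/4$ for all $j$. Then $\mu_{1/4}(F_0)\leq
v_m$. Two $1$-separated sets at distance less than $1/2$ have the same
cardinality, so $\mu_{1/2}(F_0)\geq v_m$. Thus, $F_0$ is stable of
value~$v_m$.
\end{proof}

\emph{For the rest of this section, assume that $\rr$ does not define $\N$.}

\begin{blank}\label{uniform}
Let $\mathcal A$ be a definable family of nowhere dense subsets of $I$, and let
$\e>0$. Then there exists $c$ such that $N(A,\delta)\leq c\delta^{-\e}$ for all
$A\in\mathcal A$ and $\delta\in(0,1]$.
\end{blank}

\begin{proof}
We may assume that $\e<1$, and that each $A\in\mathcal A$ is closed and
contains $0$ and~$1$. For $s>0$, let $\nu(s)$ be the number of components of
$I\setminus A$ of length at least~$s$. If $\nu(s)>0$, then $s\leq1$, and the
points $1+a/s$, where $a$ ranges over the left endpoints of these components,
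form a $1$-separated subset of $[1,2/s]$. This set varies definably. Let $V$
be given by~\ref{extremal} for the family of all such sets, and put
$V'=\set{1/v:v\in V}$. Then $V'$ is definable, bounded and nowhere dense, and
it has an $(s^2/4)$-separated subset of cardinality $\nu(s)$. By~\ref{FHM}
applied to the single set~$V'$,
$$
\nu(s)\leq N(V',s^2/8)=O(s^{-\e}).
$$
Again by~\ref{FHM}, $A$ has measure zero. So, with $J$ ranging over the
components of $I\setminus A$, the measure of $B(A,\delta)$ is
$$
2\delta+\sum_J\min(\operatorname{length}J,2\delta)
=2\delta+\int_0^{2\delta}\nu(s)\,ds=O(\delta^{1-\e}).
$$
A maximal $\delta$-separated subset of $A$ thus has $O(\delta^{-\e})$ points,
and the balls of radius $\delta$ about them cover $A$.
\end{proof}

\begin{blank}\label{porous}
Let $\mathcal Y$ be a definable family of nowhere dense subsets of $\R^n$,
$n\geq1$. Then there exists $\eta>0$ such that, for all $Y\in\mathcal Y$ and
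$s>0$, every ball of radius $s$ contains a ball of radius $\eta s$ that is
disjoint from $Y$.
\end{blank}

\begin{proof}
We may assume that the members of $\mathcal Y$ are closed, and that
$\mathcal Y$ is invariant under translations and dilations. It is then enough
to find a ball in $(0,1)^n\setminus Y$ whose radius is bounded below
independently of $Y$. We use induction on $n$.

Let $n=1$. By~\ref{uniform}, there is a $\delta$ such that $N(Y\cap
I,\delta)\leq1/(4\delta)$ for all $Y\in\mathcal Y$. After the covering balls
are removed from $(0,1)$, what remains has measure at least $1/2$ and $O(1)$
components.

Now let $Y\subseteq\R^n\times\R$. By the case $n=1$, there are closed intervals
$J_1,\dots,J_l\subseteq(0,1)$ of positive length, independent of $Y$, such that
every nowhere dense fiber $Y_x$ is disjoint from one of them. The sets
$U_i:=\set{x\in\R^n:Y_x\cap J_i=\emptyset}$ are open. For each open interval
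$J$ with rational endpoints, $\set{x:J\subseteq Y_x}$ is closed and has no
interior, so $\bigcup_iU_i$ is dense by the Baire category theorem. The set
$\bigcup_i\Bd(U_i)$ is nowhere dense and varies definably. Inductively, it is
disjoint from a ball $B\subseteq(0,1)^n$ of radius bounded below. Some $U_i$
meets $B$, hence contains $B$. Then $B\times J_i$ is disjoint from~$Y$.
\end{proof}

Parts~(1) and~(2) of the next result are forms of the strong Baire category
theorem of Fornasiero, Hieronymi and Walsberg~\cite{fhw}. They follow at once
from~\ref{porous}.

\begin{blank}\label{baire}\leavevmode
\begin{enumerate}
\item
If a definable family of nowhere dense subsets of $\R^n$ is linearly ordered
by inclusion, then its union is nowhere dense.
\item
Boolean combinations of coordinate projections of closed definable sets have
nowhere dense boundary.
\item
If $f\colon\R^n\to\R$ is definable, bounded, and upper or lower
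semicontinuous, and $r\in\N$, then $f$ is $C^r$ on a dense open set.
\end{enumerate}
\end{blank}

\begin{proof}
(1). Take $\eta$ as in~\ref{porous}. If the union were dense in a ball $B$ of
radius $s$, then some finite subset of it would meet every ball of radius $\eta
s$ in $B$. But a finite subset lies in one member of the family.

(2). The sets with nowhere dense boundary form a boolean algebra, so it is
enough to consider a projection $A$ of a closed definable set. Then $A$ is the
union of an increasing definable family of compact sets $A^t$, $t>0$. Each
$A^t\setminus\Int(A)$ is closed and has no interior, so $A\setminus\Int(A)$ is
nowhere dense by~(1). Now use that
$\Bd(A)\subseteq\Bd(\Int(A))\cup\Cl(A\setminus\Int(A))$.

(3). A semicontinuous function is continuous at each point of a dense set. So
for $t>0$, the closed set of points at which the oscillation of $f$ is at
least $t$ is nowhere dense. By~(1), $f$ is continuous on a dense open definable
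set. Apply~\ref{HW}.
\end{proof}

Here is our substitute for cell decomposition. At a given resolution, and over
a dense open set, a compact nowhere dense set looks like finitely many smooth
graphs.

\begin{blank}\label{branches}
Let $n,r\geq1$ and $\mathcal Y$ be a definable family of compact nowhere dense
subsets of $I^{n+1}$. Then there exists $c$ and, for all $Y\in\mathcal Y$ and
$\delta\in(0,1]$, there exist $G\subseteq Y$ and a dense open
$U\subseteq\R^n$, both definable uniformly in $Y$ and $\delta$, such that:
\begin{enumerate}
\item
For $w\in U$, every point of $Y_w$ is within $c\delta$ of a point of $G_w$.
\item
Every point of $U$ has an open neighborhood $V$ such that $G\cap(V\times\R)$
is the union of the graphs of finitely many \textup(possibly zero\textup)
$C^{r+1}$ functions $f_1<\dots<f_l$ on $V$, and each
$\partial^{r+1}f_i/\partial w_n^{r+1}$ has constant sign.
\end{enumerate}
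\end{blank}

\begin{proof}
Put
$$
G=\set{(w,z)\in Y:Y_w\cap[z-\delta,z)=\emptyset}.
$$
The fibers of $G$ are finite. Let $U_0$ be the open set of all $w\in\R^n$ that
have a neighborhood as in~(2). By compactness of $I$, we have $w\in U_0$ if and
only if, for every $z\in I$, there is an open box $V\times J$ about $(w,z)$
whose intersection with $G$ is either empty or the graph of a $C^{r+1}$
function $f\colon V\to J$ such that $f(w)=z$ and
$\partial^{r+1}f/\partial w_n^{r+1}$ has constant sign. Thus, $U_0$ is
definable uniformly in $Y$ and~$\delta$.

We show that $U_0$ is dense. For $s$ in the finite set
$\Sigma:=\delta\Z\cap[-1,1]$, put
$$
f_s^+(w)=\min\bigl((Y_w\cap[s,\infty))\cup\{3\}\bigr),\qquad
f_s^-(w)=\max\bigl((Y_w\cap(-\infty,s])\cup\{-3\}\bigr).
$$
As $Y$ is compact, these functions are semicontinuous. Since $\Sigma$ meets
$[z-\delta,z)$ for every $z\in I$, we have
$$
G_w=\set{f_s^+(w): s\in\Sigma,\ f_s^+(w)\leq1,\ f_s^+(w)-f_s^-(w)>\delta}.
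$$
By~\ref{baire}(3), every ball contains a ball on which all of the $f_s^\pm$ are
$C^{r+1}$. On a still smaller ball, each of the finitely many continuous
functions
$$
f_s^+-1,\qquad f_s^+-f_s^--\delta,\qquad f_s^+-f_{s'}^+,\qquad
\partial^{r+1}f_s^+/\partial w_n^{r+1}\qquad(s,s'\in\Sigma)
$$
has constant sign. This last ball is contained in $U_0$.

For $t>0$, the set of $w$ such that $Y_w$ contains an interval of length $t$ is
covered by finitely many sets $\set{w:J\subseteq Y_w}$ with $J$ a nonempty open
interval, and so is nowhere dense. By~\ref{baire}(1), the set $Q$ of all $w$
such that $Y_w$ has interior is nowhere dense. Put $U=U_0\setminus\Cl(Q)$.

It remains to check~(1). Take $\eta$ as in~\ref{porous} for the family of all
nowhere dense fibers of members of $\mathcal Y$. Let $w\in U$ and $z\in Y_w$.
The interval $(z-2\delta/\eta,z)$ contains an interval $(u-2\delta,u)$ that is
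disjoint from $Y_w$. The least element of $Y_w\cap[u,z]$ belongs to $G_w$, so
we can take $c=2/\eta$.
\end{proof}

Finally, we recall a familiar estimate from calculus.

\begin{blank}\label{calculus}
Let $r\geq1$, $y\in\R$, $s>0$, and $f\colon B(y,s)\to I$ be $C^{r+1}$ with
$f^{(r+1)}$ of constant sign. Then $\lvert f^{(r)}\rvert\leq(4r/s)^r$ on
$B(y,s/2)$.
\end{blank}

\begin{proof}
Let $u\in B(y,s/2)$. As $f^{(r)}$ is monotone, $\lvert
f^{(r)}\rvert\geq\lvert f^{(r)}(u)\rvert$ on one of $[u-s/2,u]$ and
$[u,u+s/2]$. The $r$-th difference of $f$ across that interval, with step
$s/(2r)$, has absolute value at most $2^r$. It equals $(s/(2r))^rf^{(r)}(\xi)$
for some $\xi$ in the interval.
\end{proof}

\section{Main results}\label{S:main}

We begin with approximation by polynomials off a set of small measure. Let
$Y\subseteq I^n\times I$ and $\delta>0$. A \textbf{$\delta$-fit} for $Y$ is a
pair $(E,\mathcal P)$, where $E\subseteq I^n$ is a Borel set of measure at most
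$\delta$ and $\mathcal P$ is a finite set of real polynomials in $n$ variables,
such that
$$
(w,z)\in Y\ \text{ and }\ w\notin E\quad\Longrightarrow\quad
\abs{z-P(w)}\leq\delta\ \text{ for some }P\in\mathcal P.
$$
The \textbf{size} of the fit is $\#\mathcal P$, and its \textbf{degree} is the
largest degree of a member of $\mathcal P$.

\begin{blank}\label{fit}
Suppose that $\rr$ does not define $\N$. Let $\mathcal Y$ be a definable family
of nowhere dense subsets of $I^{n+1}$, and let $\e>0$. Then there exist $c$ and
$d$ such that, for all $\delta\in(0,1]$, every $Y\in\mathcal Y$ has a
$\delta$-fit of size at most $c\delta^{-\e}$ and degree at most~$d$.
\end{blank}

\begin{proof}
We use induction on $n$. The case $n=0$ is~\ref{uniform}, with $E=\emptyset$.
Let $n\geq1$, and assume the result for all definable families of nowhere dense
subsets of $I^n$ and all exponents. We may assume that $\e<1$ and that the
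members of $\mathcal Y$ are compact. As we can rescale $\delta$ and $\e$
afterward, it is enough to find $E$ of measure $O(\delta)$, and
$O(\delta^{-4\e})$ polynomials of degree $O(1)$, that give errors $O(\delta)$.

Fix an integer $r\geq1/\e$; note that $r\geq2$. Given $Y$ and $\delta$, take
$G$ and $U$ as in~\ref{branches}. We write points of $\R^{n+1}$ as $(x,y,z)$
with $x\in\R^{n-1}$ and $y,z\in\R$.

\subsubsection*{Locating the singularities}
The set $I^n\setminus U$ is nowhere dense and varies definably. Inductively, it
has a $\delta^2$-fit $(E_0,\mathcal A)$ of size $O(\delta^{-\e})$ and degree
$O(1)$. Add the constants $0$ and $1$ to $\mathcal A$, and put
$$
E_1=(E_0\times I)\cup\bigcup_{a\in\mathcal A}
\set{(x,y)\in I^n:\abs{y-a(x)}\leq2\delta^2}.
$$
The measure of $E_1$ is at most $\delta^2+4\delta^2\#\mathcal A=O(\delta)$.

\subsubsection*{Choosing the nodes}
Put $\tau=\delta^{1/r}/8$. Let $\mathcal L$ consist of the intervals
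$$
\pm\bigl[\delta^2(1+\tau)^i,\ \delta^2(1+\tau)^{i+1}\bigr],
\qquad i\in\N,\quad\delta^2(1+\tau)^i\leq1.
$$
They cover $\set{t:\delta^2\leq\abs t\leq1}$. If $t\in L\in\mathcal L$, then $L$
has length at most $\tau\abs t$. Also,
$$
\#\mathcal L=O\bigl(1+\tau\inv\log(1/\delta)\bigr)=O(\delta^{-2\e}).
$$
For $L\in\mathcal L$, let $t_{L,1}<\dots<t_{L,r}$ be equally spaced points of
$L$ that include its endpoints. Let $\ell_{L,j}$ be the polynomial of degree
$r-1$ that is $1$ at $t_{L,j}$ and $0$ at the other $t_{L,i}$. Then
$\abs{\ell_{L,j}}\leq r^r$ on $L$.

\subsubsection*{Approximating the values at the nodes}
For $a\in\mathcal A$, $L\in\mathcal L$ and $1\leq j\leq r$, put
$$
W_{a,L,j}=\set{(x,z)\in I^n:(x,a(x)+t_{L,j})\in U\text{ and }
(x,a(x)+t_{L,j},z)\in G}.
$$
By~\ref{branches}(2), near each of its points this set is contained in finitely
many graphs of continuous functions of $x$. Hence, it is nowhere dense. It also
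varies definably: it is defined by a fixed formula from $\delta$, the real
number $t_{L,j}$, a parameter for $Y$, and the $O(1)$ coefficients of $a$. (We
do not need the collections $\mathcal A$ and $\mathcal L$ themselves to be
uniformly definable.) By the inductive assumption with exponent $\e/(4r)$,
the set $W_{a,L,j}$ has a $\delta^4$-fit $(E_{a,L,j},\mathcal B_{a,L,j})$ of
size $O(\delta^{-\e/r})$ and degree $O(1)$. There are $O(\delta^{-3\e})$
triples $(a,L,j)$, so
$$
E:=E_1\cup\bigcup_{a,L,j}(E_{a,L,j}\times I)
$$
has measure $O(\delta)$. Let $\mathcal P$ be the set of all polynomials
\begin{equation}\label{eq:P}
\sum_{j=1}^rb_j(x)\,\ell_{L,j}(y-a(x)),\qquad
a\in\mathcal A,\quad L\in\mathcal L,\quad b_j\in\mathcal B_{a,L,j}.
\end{equation}
Their degrees are $O(1)$, and their number is
$O(\delta^{-3\e}(\delta^{-\e/r})^r)=O(\delta^{-4\e})$.

\subsubsection*{Estimating the error}
Let $(x,y,z)\in Y$ with $(x,y)\notin E$. Choose $a\in\mathcal A$ so that
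$D:=\abs{y-a(x)}$ is least. Then $2\delta^2<D\leq\min(y,1-y)$. Every point of
$B(y,D/2)$ lies in $I$ and is at distance more than $\delta^2$ from $a'(x)$ for
all $a'\in\mathcal A$. As $x\notin E_0$, it follows that
$$
\{x\}\times B(y,D/2)\subseteq U.
$$
By~\ref{branches}(2) and connectedness, the part of $G$ over this segment is a
union of graphs of $C^{r+1}$ functions $B(y,D/2)\to I$ whose derivatives of
order $r+1$ have constant sign. By~\ref{branches}(1), one of them, say $f$,
satisfies $z-f(y)=O(\delta)$. By~\ref{calculus}, $\lvert
f^{(r)}\rvert\leq(8r/D)^r$ on $B(y,D/4)$.

Choose $L\in\mathcal L$ containing $y-a(x)$. Its length is at most $\tau D\leq
D/8$, so $a(x)+L\subseteq B(y,D/4)$. The error formula for Lagrange
interpolation gives
$$
\Bigl\lvert f(y)-\sum_{j=1}^rf(a(x)+t_{L,j})\,\ell_{L,j}(y-a(x))\Bigr\rvert
\leq(\tau D)^r(8r/D)^r=r^r\delta.
$$
For each $j$, we have $(x,f(a(x)+t_{L,j}))\in W_{a,L,j}$ and $x\notin
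E_{a,L,j}$. Hence, there exists $b_j\in\mathcal B_{a,L,j}$ such that
$\abs{f(a(x)+t_{L,j})-b_j(x)}\leq\delta^4$. The corresponding polynomial $P$
in~\eqref{eq:P} satisfies $z-P(x,y)=O(\delta)$.
\end{proof}

Next, we remove the exceptional set. Of course, all of $Y$ might lie over it.
The remedy is to approximate a level set of the distance to $Y$ instead, in
every coordinate direction. That set separates space near each point of $Y$,
so it cannot be hidden in all directions at once. By a \textbf{polynomial
graph} in $\R^n$ we mean a set $\set{x:x_j=P(\pi_jx)}$, where $1\leq j\leq n$,
the map $\pi_j$ deletes the $j$-th coordinate, and $P$ is a polynomial. Its
degree is that of~$P$.

\begin{blank}\label{graphs}
Suppose that $\rr$ does not define $\N$. Let $\mathcal Y$ be a definable family
of nowhere dense subsets of a fixed bounded subset of $\R^n$, $n\geq1$, and let
$\e>0$. Then there exist $c$ and $d$ such that, for all $Y\in\mathcal Y$ and
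$\delta\in(0,1]$, there are polynomial graphs $S_1,\dots,S_l$ of degree at most
$d$ with $l\leq c\delta^{-\e}$ and $Y\subseteq\bigcup_iB(S_i,\delta)$.
\end{blank}

\begin{proof}
By translating and dilating, we may assume that $\emptyset\neq
Y\subseteq[1/3,2/3]^n$. It is enough to treat small $\delta$, and to obtain
neighborhoods of radius $O(\delta)$. Put
$$
Y'=\set{x\in I^n:\dis(x,Y)=\delta}.
$$
This set is closed and varies definably. It has no interior, because
$\dis(x,Y)$ decreases as $x$ moves toward a nearest point of $\Cl(Y)$. For each
$j$, apply~\ref{fit} with $x_j$ as the last variable to obtain a $\delta^n$-fit
$(E_j,\mathcal P_j)$ for $Y'$ of size $O(\delta^{-\e})$ and degree $O(1)$. We
claim that every $p\in Y$ is within $O(\delta)$ of one of the graphs
$\set{x:x_j=P(\pi_jx)}$ with $P\in\mathcal P_j$.

By~\ref{porous}, there exists $q$ such that $\abs{p-q}=O(\delta)$ and
$\dis(q,Y)\geq2\delta$. For $0\leq j\leq n$, put
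$p^j=(q_1,\dots,q_j,p_{j+1},\dots,p_n)$. For $j\geq 1$, the set of $u\in
B(0,\delta)$ such that $\pi_j(p^j+u)\in E_j$ has measure at most
$2\delta^{n+1}$. Since $2n\delta^{n+1}<(2\delta)^n$, there exists $u\in
B(0,\delta)$ with $\pi_j(p^j+u)\notin E_j$ for $j=1,\dots,n$. The polygonal
path through $p^0+u,\dots,p^n+u$ stays within $O(\delta)$ of $p$, hence in
$I^n$. As
$$
\dis(p+u,Y)<\delta<\dis(q+u,Y),
$$
the path meets $Y'$, say at a point $x$ of its $j$-th segment. Then
$\pi_jx=\pi_j(p^j+u)\notin E_j$, so $\abs{x_j-P(\pi_jx)}\leq\delta^n$ for some
$P\in\mathcal P_j$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We use induction on $n$. The case $n=0$ is trivial. Let $n\geq1$, and assume the
result in all lower arities. We may take $H$ to be an integer. Observe that if
$C$ is a block of a set and $V$ is open and semialgebraic, then the components
of $C\cap V$ are open in $C$, and so are blocks of the same set.

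\subsubsection*{Claim}
If $X\subseteq\R^n$ varies definably, and $S\subseteq\R^n$ is nowhere dense and
varies semialgebraically, then $(X\cap S)(g,H)$ is covered by $O(H^\e)$ blocks
of $X$ that vary semialgebraically.

To see this, we may assume that $S$ is a cell. For some $k<n$, a coordinate
projection $\pi$ maps $S$ homeomorphically onto an open subset of $\R^k$. It
maps $(X\cap S)(g,H)$ into $(\pi(X\cap S))(g,H)$. Inductively, the latter set
is covered by $O(H^\e)$ blocks of $\pi(X\cap S)$ that vary semialgebraically.
By the observation, we may take them to be contained in $\pi S$. Their
preimages in $S$ are blocks of $X$, and the claim follows.

\medskip
Let $X\in\mathcal X$. The claim takes care of the points that have a coordinate
in $\{-1,0,1\}$. The rest of $\R^n$ consists of $4^n$ open boxes. Each is mapped
homeomorphically onto $(0,1)^n$ by a map with coordinates $\pm x_i^{\pm1}$, and
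such maps preserve degrees and heights. Using the observation again, we reduce
to the case that $\emptyset\neq X\subseteq(0,1)^n$. Put
$$
Y=\Bd(\Int(X))\cup\Bd(\Cl(X)).
$$
Then $Y$ is a nowhere dense subset of $I^n$ that varies definably. Suppose that
$C$ is an open semialgebraic cell that meets $X$ and is disjoint from $Y$. By
connectedness, $C\subseteq\Cl(X)$ and $C$ is compatible with $\Int(X)$. As $C$
is open, it is a block of $X$.

Take $e$ and $M$ as in~\ref{dioph} for $n$, $g$ and $\e$. Apply~\ref{graphs}
with exponent $\e/M$ and $\delta=H^{-M}$. We obtain nowhere dense sets
$S_1,\dots,S_l$, varying semialgebraically, such that $l=O(H^\e)$ and
$$
Y\subseteq T:=\bigcup_{i=1}^lB(S_i,H^{-M}).
$$
By~\ref{dioph}, $(X\cap T)(g,H)$ is covered by $O(H^{2\e})$ zero sets of nonzero
polynomials of degree at most $ne$. By the claim, it is covered by $O(H^{3\e})$
blocks of $X$. By~\ref{cells}, $X\setminus T$ is covered by $O(H^{(2^n-1)\e})$
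cells that vary semialgebraically, meet $X$, and are disjoint from $T$. The open
ones are blocks of $X$, and the claim applies to each of the others. Altogether,
$X(g,H)$ is covered by $O(H^{3\e}+H^{2^n\e})$ blocks of $X$ that vary
semialgebraically. As $\e$ is arbitrary, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Suppose that $\rr$ does not define $\N$, and let $X$ be definable. Assume either
that $X$ is a boolean combination of projections of closed definable sets, or
that $\rr$ is noiseless. We show that every block of $X$ is contained in $X$.
Then a block that meets $X\setminus X\alg$ is a single point, so $X$ has the
Pila--Wilkie property by Theorem~B.

Suppose that a block $C$ is not contained in $X$. Then $k:=\dim C\geq1$. By cell
decomposition, there is a continuous semialgebraic injection $h\colon I^k\to C$
such that $h((0,1)^k)$ is open in $C$. Thus, $h\inv(X)$ is dense and codense in
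$(0,1)^k$. In the first case, $h\inv(X)$ is again a boolean combination of
projections of closed definable sets, which contradicts~\ref{baire}(2). In the
second case, we contradict the fact that, in a noiseless structure, every
definable subset of every $\R^k$ has interior or is nowhere
dense~\cite[\S7, Main Lemma]{tameness}.

For the converse of~(a), note that $\N$ is closed, $\N\alg=\emptyset$, and
$\#\N(1,H)\geq H$. For the converse of~(b), let $A\subseteq\R$ be definable,
without interior, and dense in a nonempty open interval~$J$. Then $(J\cap
A)\alg$ and $(J\setminus A)\alg$ are empty. As $\#J(1,H)$ grows at least
linearly, $J\cap A$ and $J\setminus A$ cannot both have the Pila--Wilkie
property.
\end{proof}

\subsubsection*{Remark}
The proof shows that the bounds in Theorem~A are uniform over any definable
family of sets of the kind allowed there.

\begin{proof}[Proof of Theorem~C]
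We may assume that $n\geq1$ and $\e<1$. It is enough to treat small $\delta$,
and to obtain distance $O(\delta)$ using $O(\delta^{-2^n\e})$ sets. The set
$Y:=\set{x\in\R^n:\dis(x,X)=2\delta}$ is nowhere dense, lies in $[-2,3]^n$, and
varies definably. By~\ref{graphs},
$$
Y\subseteq T:=\bigcup_{i=1}^lB(S_i,\delta^{n+1}),
$$
where $l=O(\delta^{-\e})$ and the $S_i$ are nowhere dense and vary
semialgebraically. By~\ref{YG} with $r=1$, we have
$N(S_i\cap[-2,3]^n,s)=O(s^{1-n})$ for $s\in(0,1]$. Hence, the measure of
$T\cap[-1,2]^n$ is $O(\delta^{n+1-\e})$, which is less than $(2\delta)^n$ for
small $\delta$. So $T$ contains no ball $B(p,\delta)$ with $p\in X$.

By~\ref{cells}, $\R^n\setminus T$ is a union of $O(\delta^{-2^n\e})$ cells that
vary semialgebraically. Keep those that meet $B(X,\delta)$. Every point of $X$
is within $\delta$ of a kept cell. A kept cell $C$ is connected and disjoint
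from $Y$, so $C\subseteq B(X,2\delta)$ and $\Cl(C)\subseteq B(X,3\delta)$.

If $k\geq n$, then the sets $\Cl(C)$ are as required. Otherwise, let $\pi$ be a
coordinate projection on $\R^{k+1}$. The compact set $\pi X$ has no interior and
varies definably. By~\ref{porous}, there exists $\eta>0$, independent of $X$,
$\pi$ and $\delta$, such that every ball of radius $3\delta/\eta$ has a point
outside $B(\pi X,3\delta)$, hence outside $\pi(\Cl(C))$. By~\ref{collapse}, we
can replace each $\Cl(C)$ by a compact subset of dimension at most $k$ that
varies semialgebraically and is at Hausdorff distance $O(\delta)$ from it.
\end{proof}

We conclude this section with some consequences. Together with~\ref{YG},
Theorem~C yields a parametrization theorem.

\begin{blank}\label{param}
Let $\rr$, $\mathcal X$, $k$ and $\e$ be as in Theorem~C, and let $r\geq1$. Then
there exists $c$ such that, for all $X\in\mathcal X$ and $\delta\in(0,1]$, there
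are at most $c\delta^{-\e}$ semialgebraic $C^r$ maps $(0,1)^k\to\R^n$, with
partial derivatives of orders $1,\dots,r$ of norm at most $1$, the union of
whose images is at Hausdorff distance at most $\delta$ from $X$.
\end{blank}

Taking $r=1$, and rescaling the sets $X\cap\Cl(B(p,R))$ to lie in $I^n$, we
obtain

\begin{blank}\label{assouad}
Suppose that $\rr$ does not define $\N$. Let $\mathcal X$ be a definable family
of closed subsets of $\R^n$ of dimension at most $k$, and let $\e>0$. Then there
exists $c$ such that $N(X\cap B(p,R),s)\leq c(R/s)^{k+\e}$ for all
$X\in\mathcal X$, $p\in\R^n$ and $0<s\leq R$.
\end{blank}

For one closed set, this is the bound on Assouad dimension due to Hieronymi and
Miller~\cite{hm}, whose proof also passes through uniform estimates. The point
here is that the family is arbitrary.

The \textbf{open core} of an ordered structure is the reduct generated by its
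open definable sets. Dolich, Miller and Steinhorn~\cite{dms} raised the question
of whether o-minimality of the open core is preserved under elementary
equivalence. Block Gorman and Elbaz Saban~\cite{bge} recently found a
counterexample that expands $(\Q,<)$. There is none that expands $\rbar$.

\begin{blank}\label{UF}
If $\rr$ has o-minimal open core, then the members of any definable family of
finite sets have bounded cardinality, and every structure elementarily
equivalent to $\rr$ has o-minimal open core.
\end{blank}

\begin{proof}
By taking projections, it is enough to consider a family of nonempty finite
subsets of $\R$. Apply~\ref{extremal} to the family of all $1$-separated subsets
of $[1,\infty)$ that are images of its members under affine bijections. The
resulting closed discrete set $V$ is finite, and $\#V$ bounds the cardinalities.
This uniform finiteness passes to elementarily equivalent structures, as does
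definable completeness. By the first main result of~\cite{dms}, an expansion of
a densely ordered group with these two properties has o-minimal open core.
\end{proof}

\section{Discussion and open issues}\label{S:conc}

The hypothesis of Theorems~B and~C cannot be weakened. The conclusion of the
first fails for $\N$. That of the second fails for
$\{0\}\cup\set{1/m:0<m\in\N}$, whose covering numbers are of order
$\delta^{-1/2}$. Nor can we do without blocks in which $X$ is dense and codense:
the expansion of $\rbar$ by the set of real algebraic numbers does not define
$\N$~\cite{densepairs}, and that set contains no infinite connected set. The
bound $O(H^\e)$ is essentially best possible already for subanalytic
curves~\cite{pw}. Finally, the Cantor set of~\cite{fkms} shows that~\ref{param}
has no exact version, even with countably many maps.

The maps in~\ref{param} take values near $X$. Can they be replaced by definable
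maps that take values in $X$? We do not know. Our constants are ineffective,
since they come from applying~\ref{FHM} to the set produced in~\ref{extremal}.
It would be interesting to have explicit ones for structures such as
$(\rbar,2^\Z)$.

The proof of~\ref{extremal} uses only order and addition, but its applications
use multiplication in order to rescale finite sets. Does~\ref{UF} hold for
expansions of $(\R,<,+)$? One can also ask for a counterpart of Theorem~A for
expansions of the $p$-adic field. The missing ingredients there are analogues
of~\ref{FHM} and of our use of monotonicity.

It remains to say where the methods come from. The emphasis on Minkowski
dimension in this subject goes back to~\cite{fkms}, where it is credited to
Kurdyka. Intersecting with auxiliary hypersurfaces and arguing by induction in
families is the scheme of~\cite{pw}. Our blocks are adapted from those of
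Pila~\cite{pilaalg}, and the idea of replacing containment by density is
Eleftheriou's~\cite{el}. The proof of~\ref{dioph} follows Wilkie's
use~\cite{wilkie} of the pigeonhole principle in place of the determinants
of~\cite{bp}. That such arguments tolerate small perturbations was exploited by
Habegger~\cite{habegger}, and Binyamini, Novikov and Zak~\cite{bnz} count points
by means of approximate parametrizations in the sharply o-minimal setting.
Measuring an object by the cost of approximating it semialgebraically is an idea
of Yomdin~\cite{yomdincomp}. Estimates like~\ref{calculus}, and subdivision in
geometric progression near singularities, are standard in the theory of smooth
parametrization. The decomposition into graphs of bounded slope
in~\ref{collapse} is an elementary case of that of Kurdyka~\cite{kurdyka}. What
we have added is the uniformity obtained from~\ref{extremal}, the induction by
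interpolation in~\ref{fit}, and the passage from there to~\ref{graphs}. When
$\rr$ is o-minimal, these give a proof of the Pila--Wilkie theorem in which only
semialgebraic sets are ever parametrized.

\end{document}
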